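# Continuous symmetry breaking in the long-range XXZ chain for all $1<\alpha<3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The spin-1/2 XXZ chain with ferromagnetic couplings $1/r^\alpha$ is expected to break its $U(1)$ symmetry in the ground state when $\alpha<3$ and the anisotropy is close to the ferromagnetic point. This expectation has rested on spin-wave theory, the perturbative renormalization group and finite-size numerics. Here we prove it for every $1<\alpha<3$. The zero-field ground states have in-plane long-range order uniformly in the chain length, and the order parameter approaches saturation at the ferromagnetic point. We also bound the Goldstone fluctuations with the spin-wave exponent, up to a logarithm. As a consequence, the charge variance of the entanglement spectrum grows at least as a power of the block length, which rules out a Luttinger-liquid spectrum in this region.

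## I. Introduction

Quantum fluctuations usually prevent a spin chain from breaking a continuous symmetry, even at zero temperature. Slowly decaying interactions can remove this obstruction, and the resulting order has been observed with trapped ions [1]. The long-range XXZ chain is the basic model of the effect.

Maghrebi, Gong and Gorshkov [2] identified its ordered phase by bosonization and density-matrix renormalization group calculations. Frérot, Naldesi and Roscilde [3] obtained the spin-wave exponents of its fluctuations. Schneider, Thomson and Sanchez-Palencia [4] found that the entanglement spectrum of the critical phase is approximately that of the short-range chain at a rescaled anisotropy. Combining this fitted rescaling with first-order flow equations, they located the transition to the ordered long-range XY (LRXY) phase. Their criterion predicts order close to the ferromagnetic point for every $\alpha<3$. Related models have since been studied by quantum Monte Carlo [5].

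These methods do not prove that the order survives the thermodynamic limit. The classical rigorous tool, reflection positivity, covers power-law couplings [6,7]. However, it requires an anisotropy $\Delta\le0$ in the convention used below, and its infrared integral diverges as $\alpha\to3$. Recent proofs avoid it for the isotropic ferromagnet in dimensions $d\ge3$ [8], and use it only at finite scales for the Hubbard model in $d\ge2$ [9]. To our knowledge, no earlier result gives order in the easy-plane spin-1/2 chain for $0<\Delta<1$, or for $\alpha$ arbitrarily close to 3.

In this paper we prove that the LRXY phase exists throughout $1<\alpha<3$, and we derive a quantitative constraint on its entanglement spectrum.

Section II states the results. Section III introduces the loop representation, and Sec. IV estimates the transverse fluctuations. Long-range order is deduced in Sec. V, and the entanglement spectrum is treated in Sec. VI. We conclude in Sec. VII. Four lemmas are proved in the appendices.

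## II. Model and approach

Consider $N$ spins 1/2 on a ring, with

$$H=-\sum_{i\ne j}J_{ij}\left(S^x_iS^x_j+S^y_iS^y_j+\Delta S^z_iS^z_j\right).\tag{1}$$

Here $J_{ij}=J(r)$ depends on the ring distance $r$. We assume only

$$J(r)\ge r^{-\alpha},\qquad \bar J=2\sum_{r\ge1}J(r)<\infty .$$

The choice $J(r)=r^{-\alpha}$ is the model of Ref. [4] with periodic boundary conditions. We put

$$\epsilon=1-\Delta,\qquad \sigma=(3-\alpha)/2 .$$

An *arc* $I$ is a set of consecutive sites, possibly the whole ring, and $S^a_I=\sum_{i\in I}S^a_i$. The positive constants $c,C$ depend only on $\alpha$ and $\bar J$ and may change from line to line.

**Theorem.** *Let $1<\alpha<3$. There are $\epsilon_0>0$ and $N_0$, depending only on $\alpha$ and $\bar J$, such that the following holds for $0<\epsilon\le\epsilon_0$ and $N\ge N_0$.*

*(a) Every ground state of $H$ satisfies*

$$\frac{\langle (S^x_{\rm tot})^2+(S^y_{\rm tot})^2\rangle}{N^2}\ge\frac14-C\left(\epsilon^{\sigma/9}+\frac{N^{-\sigma/3}}{\epsilon}\right).\tag{2}$$

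*(b) For $N^{1-\alpha-\sigma/2}\le h\le1$, the ground state of $H-hS^x_{\rm tot}$ has*

$$\langle S^x_i\rangle\ge\tfrac12-C(\epsilon^{\sigma/9}+N^{-\sigma/3}).$$

*For every arc of length $\ell\ge2$ it also satisfies*

$$\operatorname{Var}S^x_I+\operatorname{Var}S^y_I\le C\ell^2(\ell^{-\sigma}+N^{-\sigma/2})\ln\ell .\tag{3}$$

*(c) In a ground state of $H$ with definite $S^z_{\rm tot}$, every arc of length $2\le\ell\le N/2$ satisfies*

$$\operatorname{Var}S^z_I\ge c/\delta,\qquad \delta=\left(\ell^{-\sigma}+N^{-\sigma/2}/\epsilon\right)\ln\ell,\tag{4}$$

*provided $\delta\le c$.*

We take $\epsilon_0$ small enough that the limits $N\to\infty$ in (a) and (b) are positive. Part (a) is then long-range order, and part (b) gives a spontaneous magnetization. The exponent $\sigma$ in (3) and (4) is the one predicted in Ref. [3].

The proof uses random loops that are cut by a small field. We condition on the closed loops and study a hitting probability in their complement. This exposure, the Markov description of the hitting probability, and the use of zero-free polynomials to control the exposed set appear in Ref. [8] for the isotropic model at positive temperature. Three further steps are needed here:

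1. We also condition on the $S^z$ world lines, which makes the Markov equation exact in the presence of anisotropy.
2. We use transport in imaginary time, which supplies the estimate for $2\le\alpha<3$.
3. We close the estimates by a Gaussian bound on magnon moments and continuity in $\Delta$.

## III. Loop representation

### A. Loops and paths

Let $X,Y,Z$ be the Pauli matrices, and define

$$T_{ij}=\tfrac12(1+X_iX_j+Y_iY_j+Z_iZ_j),\qquad B_{ij}=T_{ij}-Z_iZ_j,\qquad \Pi_i=\tfrac12(1+X_i).$$

Put $b=\epsilon/2$. Let $k_{ij}$ be a real function of the distance with $|k_{ij}|\le J_{ij}$. We study

$$H'=-\sum_{i<j}(u_{ij}T_{ij}+v_{ij}B_{ij})-h\sum_i\Pi_i,\qquad u=J-b(J+k),\quad v=b(J-k).\tag{5}$$

Up to a constant,

$$H'=H+bO_k-hS^x_{\rm tot},\qquad O_k=\sum_{i<j}k_{ij}(X_iX_j+Y_iY_j).$$

The term $O_k$ will serve to remove the field in Secs. V and VI.

Until then, $\langle\cdot\rangle$ is the Gibbs state of $H'$ at inverse temperature $\beta$. We assume

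$$0\le b\le\tfrac14,\qquad N^{1-\alpha-\sigma/2}\le h\le1,\qquad\beta\ge10N .$$

In particular, $J/2\le u\le J$ and $0\le v\le2bJ$.

We use the standard Poisson expansion of $\operatorname{Tr}e^{-\beta H'}$ [10,11]. Imaginary time is periodic with period $\beta$. Each pair of sites carries *crosses* at rate $u_{ij}$ and *bars* at rate $v_{ij}$, together called *links*. Each site carries *pins* at rate $h$.

A trajectory follows the time line of a site. At a link it jumps to the other site, keeping its time direction at a cross and reversing it at a bar. It stops at a pin. Space-time thus splits into components, which are closed *loops* or *paths* running from pin to pin. The measure $\mathbb P$ is the Poisson law reweighted by $2^{\#\text{loops}}$.

The expansion can be read in two bases.

- **Magnon basis.** Let $X|0\rangle=|0\rangle$ and $|1\rangle=Y|0\rangle$, and put $\hat n=|1\rangle\langle1|$. Then $T$ is the exchange operator, $B=(|00\rangle+|11\rangle)(\langle00|+\langle11|)$, and $\Pi=|0\rangle\langle0|$. Paths have colour 0, and loops have independent fair colours 0 or 1.
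- **$Z$ basis.** Now $B=(|{\uparrow\downarrow}\rangle+|{\downarrow\uparrow}\rangle)(\langle{\uparrow\downarrow}|+\langle{\downarrow\uparrow}|)$, and all entries of $\Pi$ equal $1/2$. Every component has an independent fair orientation, with $Z=+1$ where it points upward in time.

We include the colours and orientations in $\mathbb P$.

Let $D$ be the union of the loops, let $o=(0,0)$, and put $p=\mathbb P(o\in D)$. Write $\leftrightarrow$ for lying in the same component, and set $G_{ij}=\mathbb P((i,0)\leftrightarrow(j,0))$. An inserted $Y$ flips the colour. Hence, for $i\ne j$ and any set of sites $V$,

$$\langle\hat n_i\rangle=\frac p2,\qquad \langle Y_iY_j\rangle=G_{ij},\qquad \langle X_iX_j\rangle\le1-p+G_{ij},\qquad \Big|\Big\langle\prod_{i\in V}Z_i\Big\rangle\Big|\le\Big\langle\prod_{i\in V}Y_i\Big\rangle .\tag{6}$$

In the last inequality, a configuration contributes only if every component meets $V$ an even number of times. It then contributes $\pm1$ to the $Z$ product and $1$ to the $Y$ product. Likewise,

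$$\langle e^{tH'}Y_je^{-tH'}Y_i\rangle=\mathbb P((i,0)\leftrightarrow(j,t)).$$

We denote by $\bar G(\ell)$ the average of $G_{ij}$ over the distinct pairs of an arc of length $\ell$.

### B. A priori bounds

First,

$$G_{ij}\le\sqrt{2p},\qquad \int_0^\beta\sum_j\mathbb P(o\leftrightarrow(j,t))\,dt\le\frac4h .\tag{7}$$

The first bound follows from $Y_iY_j=Y_j\,|0\rangle\langle1|_i+\text{h.c.}$ and the Cauchy–Schwarz inequality. For the second, fix the links. The pins on the closed trajectory through $o$ have density at most 2 with respect to a Poisson process of rate $h$. For that process, the component of $o$ has mean length at most $2/h$.

Next, use $|0\cdots0\rangle$ as a trial state. Since $\|B\|=2$ and the entropy is at most $N\ln2$,

$$\sum_{i<j}u_{ij}\langle1-T_{ij}\rangle\le\sum_{i<j}v_{ij}+\frac{N\ln2}{\beta}.$$

Translation invariance gives $\langle1-T_{ij}\rangle\le C(b+\beta^{-1})r^\alpha$ at distance $r$. By (6), $p\le2\langle1-T_{ij}\rangle+3G_{ij}$. Averaging over an arc, we obtain

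$$p\le C(b+\beta^{-1})\ell^\alpha+3\bar G(\ell),\qquad 2\le\ell\le N .\tag{8}$$

Higher moments are controlled by the following statement of Lee–Yang type, proved in Appendix A.

**Lemma 1.** *For every set of sites $V$, there are $c_l>0$ such that*

$$R_V(w):=\Big\langle\prod_{i\in V}(1+wY_i+w^2\hat n_i)\Big\rangle=\prod_l(1+c_lw^2),\qquad \sum_lc_l=Q_V:=\frac{p|V|}2+\sum_{\substack{i,j\in V\\ i<j}}G_{ij}.\tag{9}$$

For $V=\{i,j\}$ there are at most two factors, so $\langle\hat n_i\hat n_j\rangle\le(p+G_{ij})^2/4$. It follows that $\operatorname{Cov}(X_i,X_j)\le3G_{ij}$. With $M^a_I=2S^a_I$, we conclude that

$$\operatorname{Var}M^x_I+\operatorname{Var}M^y_I\le2\ell+4\ell^2\bar G(\ell).\tag{10}$$

## IV. Transverse fluctuations

The central estimate shows that a weak decay of $\bar G$ implies a stronger one.

**Proposition.** *Suppose that*

$$p\le10^{-3}\qquad\text{and}\qquad\bar G(\ell)\le\ell^{-\sigma/6}\quad\text{for all }2\le\ell\le N.\tag{11}$$

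*Then*

$$\bar G(\ell)\le C(\ell^{-\sigma}+N^{-\sigma/2})\ln\ell\quad\text{for all }2\le\ell\le N.\tag{12}$$

The rest of this section proves the Proposition.

### A. Usable sites

Put $\tau=1/[300(\bar J+1)]$, and define the time windows $W_n=[n\tau,(n+2)\tau]$. Let $U_n$ be the set of sites $i$ whose segment $\{i\}\times W_n$ has three properties:

- it meets no link or pin and does not contain $o$;
- it lies outside $D$;
- it is oriented upward.

An arc $I$ is *good at $n$* if $|U_n\cap I|\ge|I|/8$, and *bad* otherwise.

**Lemma 2.** *Under (11), $\mathbb P(I\text{ is bad at }n)\le C|I|^{-3}$ for all $I$ and $n$.*

The proof is in Appendix B.

### B. Conditional hitting probability

Call a link *silent* if the $Z$ spins do not change at it. Let $\mathcal L$ be the collection of loops that do not contain $o$. The *environment* consists of

- the $Z$ spins at all times, the pins, and the links that are not silent;
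- the loops in $\mathcal L$, together with the links they use.

Points outside $\mathcal L$ are called *free*. We write $F_\uparrow$ for the set of free points oriented upward.

For a free point $(i,t)$, let $f_i(t)$ be the conditional probability, given the environment, that the oriented trajectory from $(i,t)$ reaches $o$ before a pin. Set $f=0$ elsewhere. Define symmetric rates

$$c_{ij}(t)=\begin{cases}u_{ij}&\text{if both points are free and their spins are parallel},\\ v_{ij}&\text{if both points are free and their spins are antiparallel},\\ 0&\text{otherwise.}\end{cases}$$

A *strand* is a free trajectory that follows only the links of the environment and is cut at the pins and at $o$.

**Lemma 3.** *Along each strand, with $s$ the length measured in the direction of its orientation, $f$ is absolutely continuous and*

$$\partial_sf_i=\sum_jc_{ij}(f_i-f_j).\tag{13}$$

The proof is in Appendix C.

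Fix a level $0<\lambda\le1$, and put

$$g=\min(f,\lambda),\qquad \theta(x)=\min(x,\lambda)+\lambda\mathbf 1_{x\ge\lambda},\qquad e_i=\sum_jc_{ij}(f_i-f_j)\,[\theta(f_i)-\theta(f_j)] .$$

Every term of $e_i$ is nonnegative. Let $\Theta(x)=\int_0^x\theta$. By (13) and the symmetry of the rates, $\sum_ie_i=2\sum_i\partial_s\Theta(f_i)$.

We integrate this identity along all strands. Closed strands contribute zero, and starting points contribute nonpositive amounts. We have $f=0$ where a strand ends at a pin, and only one strand ends at $o$. Therefore, in almost every environment,

$$\int_0^\beta\sum_ie_i\,dt\le2\Theta(1)\le4\lambda .\tag{14}$$

The density $e_i$ controls variations in both space and time:

$$\sum_jc_{ij}(g_i-g_j)^2\le e_i,\qquad \Big(\operatorname*{osc}_{W_n}g_i\Big)^2\le4\int_{W_n}e_i\,dt\quad\text{for }i\in U_n .\tag{15}$$

Here $\operatorname{osc}$ is the maximum minus the minimum. The first bound is immediate.

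For the second, note that $\partial_sg_i=0$ almost everywhere on $\{f_i\ge\lambda\}$. On $\{f_i<\lambda\}$, split the sum in (13) according to whether $f_j<\lambda$ or $f_j\ge\lambda$. This gives

$$|\partial_sg_i|\le\sqrt{\bar Je_i}+e_i/\lambda .$$

Let $E=\int_{W_n}e_i\,dt$. Since $2\tau\bar J\le1$ and $0\le g\le\lambda$, the oscillation is at most $\sqrt E+\min(\lambda,E/\lambda)\le2\sqrt E$.

### C. Space-time averages

To an arc $I$ of length $\ell$ we associate the box

$$\Lambda_I=I\times[-m\tau,m\tau],\qquad m=\lceil\ell^{(\alpha-1)/2}\rceil .$$

This aspect ratio balances the spatial and temporal errors:

$$\ell^{\alpha-2}/m\le\ell^{-\sigma},\qquad m/\ell\le2\ell^{-\sigma}.$$

**Lemma 4.** *Under (11), for every arc of length $\ell\ge2$ and every $0<\lambda\le1$,*

$$\mathbb E\,\frac1{|\Lambda_I|}\int_{\Lambda_I\cap F_\uparrow}g^2\le C\lambda(\ell^{-\sigma}+N^{-\sigma/2}).\tag{16}$$

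The integral includes the sum over sites. The proof is in Appendix D.

By (16), the mean fraction of $\Lambda_I$ that lies in $F_\uparrow$ and has $f\ge\lambda$ is at most $C(\ell^{-\sigma}+N^{-\sigma/2})/\lambda$. Integrating over $1/\ell\le\lambda\le1$ gives

$$\mathbb E\,\frac1{|\Lambda_I|}\int_{\Lambda_I\cap F_\uparrow}f\le C(\ell^{-\sigma}+N^{-\sigma/2})\ln\ell .\tag{17}$$

It remains to return to equal times. Let $q(j,t)$ be the probability that the trajectory leaving $(j,t)$ upward reaches $o$ before a pin. Since orientations are fair,

$$q(j,t)=2\,\mathbb E\big[f_j(t)\mathbf 1_{(j,t)\in F_\uparrow}\big].$$

By time reflection, $\mathbb P(o\leftrightarrow(j,t))\le q(j,t)+q(j,-t)$.

Take an arc $I$ of length $\ell$, and put $M=M^y_I$. The function $\Gamma(t)=\langle e^{tH'}Me^{-tH'}M\rangle$ is convex by its spectral representation. Moreover,

$$-\Gamma'(0)=\tfrac12\langle[M,[H',M]]\rangle\le C\ell .$$

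Let $I_0$ be an arc of length $\min(2\ell,N)$ containing all sites at distance less than $\ell$ from $0$. Then

$$\ell(\ell-1)\bar G(\ell)\le\Gamma(0)\le\Gamma(t)+C\ell t\le\ell\sum_{j\in I_0}[q(j,t)+q(j,-t)]+C\ell t .$$

Average over the positive times of $\Lambda_{I_0}$ and apply (17) to $I_0$. The last term contributes at most $C\ell^{-\sigma}$ to $\bar G(\ell)$. This proves (12). ∎

## V. Long-range order in the XY phase

### A. Continuity in the anisotropy

We now show that (11) holds for small $b$. Whenever it holds, (12) gives $\bar G(\ell)\le C_1\ell^{-\sigma/3}$ with $C_1=C_1(\alpha,\bar J)$. Taking the geometric mean with (7),

$$\bar G(\ell)\le\big(C_1\sqrt{2p}\big)^{1/2}\ell^{-\sigma/6}.$$

Choose constants in the following order.

1. Choose $p_0<10^{-3}$ with $C_1\sqrt{2p_0}\le1/4$.
2. Choose $N_0\ge2$ with $3C_1N_0^{-\sigma/3}\le p_0/2$.
3. Choose $b_0\le1/4$ and $\beta_0$ so that the first term of (8) at $\ell=N_0$ is at most $p_0/2$ for $b\le b_0$ and $\beta\ge\beta_0$.

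For $N\ge N_0$, $b\le b_0$ and $\beta\ge\beta_0$, the hypothesis (11) then implies

$$p\le p_0,\qquad \bar G(\ell)\le\tfrac12\ell^{-\sigma/6}\quad\text{for all }\ell .$$

Thus (11) implies its own strict version.

Fix $N$, $h$ and $k$. At $b=0$, the unique ground state of $H'$ is $|0\cdots0\rangle$. Hence (11) holds at $b=0$ for all sufficiently large $\beta$. At fixed $\beta$, the quantities in (11) are finitely many and continuous in $b$. The set of $b\in[0,b_0]$ where (11) holds is therefore closed, open and nonempty, so it is the whole interval.

Let $\beta\to\infty$. The Gibbs state converges to the ground state $\omega$ of $H'$. This state is unique and translation invariant by the Perron–Frobenius theorem in the $Z$ basis. It obeys (10), (11) and (12).

Use (8) with $\ell$ of order $\min(N,b^{-3/(3\alpha+\sigma)})$. Since $3\alpha+\sigma<9$,

$$p\le C(b^{\sigma/9}+N^{-\sigma/3}).\tag{18}$$

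For $k=0$, the identity $\omega(S^x_i)=(1-p)/2$ together with (10), (12) and (18) proves part (b), with $\epsilon_0\le2b_0$.

### B. Zero-field ground states

From now on take $h=N^{1-\alpha-\sigma/2}$. Let $\psi$ be any ground state of $H$. Adding the variational inequalities $\psi(H)\le\omega(H)$ and $\omega(H')\le\psi(H')$ gives

$$\psi(O_k)\ge\omega(O_k)-hN/b .\tag{19}$$

Choose the constant kernel $k_{ij}=N^{-\alpha}$, and write $\mathbf M=(M^x,M^y)$. Then $2N^\alpha O_k=|\mathbf M_{\rm tot}|^2-2N$, so

$$\psi(|\mathbf M_{\rm tot}|^2)\ge N^2(1-p)^2-2N^{2-\sigma/2}/b .\tag{20}$$

Together with (18), this proves part (a).

## VI. Entanglement spectrum

Let $\psi$ be a ground state of $H$ with definite $S^z_{\rm tot}$. It is unique within its magnetization sector by the Perron–Frobenius theorem, and hence translation invariant. The Schmidt states of an arc $I$ can be chosen with definite charges $q_l$ of $S^z_I$. In terms of the entanglement energies $\xi_l$,

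$$\operatorname{Var}S^z_I=\sum_le^{-\xi_l}q_l^2-\Big(\sum_le^{-\xi_l}q_l\Big)^2 .$$

We bound this variance by an uncertainty relation, in the spirit of Ref. [12].

Let $I'$ be an adjacent arc of the same length $\ell$, and put $\mathbf d=\mathbf M_{I'}-\mathbf M_I$. The sum of the $N$ translates of $|\mathbf d|^2$ equals a constant plus $2O_w$, where $w$ is the autocorrelation of $\mathbf 1_{I'}-\mathbf 1_I$. We have $|w|\le2\ell$, and $w$ vanishes at distances of $2\ell$ or more. The kernel $k=-w/(2\ell)^{1+\alpha}$ is therefore admissible.

For this kernel, (19), (10) and (12) give

$$\psi(|\mathbf d|^2)\le\omega(|\mathbf d|^2)+C\ell^{1+\alpha}h/b\le C\ell^2\delta,\tag{21}$$

with $\delta$ as in (4). We used $\omega(\mathbf d)=0$.

Translation invariance and the triangle inequality give

$$\psi(|\mathbf M_I|^2)\ge(\ell/N)^2\,\psi(|\mathbf M_{\rm tot}|^2).$$

If $\delta$ is small, (20) with $p\le10^{-3}$ and (21) therefore imply

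$$\psi(\mathbf M_I\cdot\mathbf M_{I'})=\psi(|\mathbf M_I|^2)-\tfrac12\psi(|\mathbf d|^2)\ge\ell^2/2 .$$

Consider the Hermitian operator

$$\mathcal K=M^x_IM^y_{I'}-M^y_IM^x_{I'}=M^x_Id^y-M^y_Id^x+2iM^z_I .$$

The second form and (21) give $\|\mathcal K\psi\|\le C\ell^2\sqrt\delta$. The first form gives $[M^z_I,\mathcal K]=2i\,\mathbf M_I\cdot\mathbf M_{I'}$. Hence

$$\sqrt{\operatorname{Var}M^z_I}\;\|\mathcal K\psi\|\ge\ell^2/2,$$

which proves part (c). ∎

In particular, for large $\ell$ and large $N$ respectively,

$$\liminf_{N\to\infty}\operatorname{Var}S^z_I\ge c\,\frac{\ell^{(3-\alpha)/2}}{\ln\ell},\qquad \operatorname{Var}S^z_{\text{half ring}}\ge c\,\epsilon\,\frac{N^{(3-\alpha)/4}}{\ln N}.$$

A Luttinger liquid with parameter $K$ has instead $\operatorname{Var}S^z_I\simeq(K/\pi^2)\ln\ell$ [13]. In the region of the Theorem, no rescaling of the anisotropy can therefore map the charge-resolved entanglement spectrum onto that of a Luttinger liquid. This is consistent with the loss of self-similarity observed numerically in Ref. [4].

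## VII. Conclusion

We have proved that the spin-1/2 long-range XXZ chain breaks its $U(1)$ symmetry in an interval $1-\epsilon_0(\alpha)\le\Delta<1$ for every $1<\alpha<3$. The closure of the ordered region thus contains the point $(\alpha,\Delta)=(3,1)$, where Refs. [2,4] predict that the phase ends. The order is present in the zero-field ground states of finite rings, and the fluctuation bounds carry the spin-wave exponent up to a logarithm. Only a lower bound on the couplings and their summability are used.

Several questions remain. Our $\epsilon_0(\alpha)$ is small and does not locate the transition line. We do not prove the expected absence of order for $\alpha\ge3$, nor derive the self-similarity inside the Luttinger-liquid phase. The exponent $\sigma/9$ and the half-ring exponent are not expected to be optimal.

## Appendix A: Zeros of the magnon generating function

We prove Lemma 1 by contraction of zero-free polynomials, following the method of Asano, Suzuki–Fisher and Lieb–Sokal [14]. The passage from zeros to Gaussian moment bounds goes back to Newman [15].

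Call a polynomial *stable* if it is identically zero or has no zero when all its variables have positive real part. Stability is preserved by products, by differentiation, and by setting a variable to zero. These are standard consequences of the Gauss–Lucas and Hurwitz theorems [16].

Suppose that $P=P_0+P_1\zeta+P_2\eta+P_3\zeta\eta$ is stable, with coefficients depending on other variables. Then $tP(t,1/t)$ is stable, and so is its $t$-derivative at $t=0$, which is $P_0+P_3$. We call the passage from $P$ to $P_0+P_3$ a *contraction*.

To an operator $O$ associate its symbol in the magnon basis,

$$\sum_{\mathbf n,\mathbf n'}\langle\mathbf n|O|\mathbf n'\rangle\prod_i\zeta_i^{n_i}\eta_i^{n'_i}.$$

Operator products and traces are obtained from symbols by multiplication and contraction. We check that all the factors we need have stable symbols.

For $\kappa\ge0$, the one-site symbols of $1+\kappa\Pi$ and $1+wY+w^2\hat n$ are

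$$1+\kappa+\zeta\eta,\qquad \zeta\eta\,[(w+1/\zeta)(w+1/\eta)+1].$$

Both are stable, with $w$ regarded as a further variable. Indeed, a product of two numbers with positive real part is never a negative real number. The case $\kappa=0$ covers the identity.

After relabelling the variables, the symbols of $1+\kappa T$ and $1+\kappa B$ both have the form

$$(1+z_1z_2)(1+z_3z_4)+\kappa(1+z_1z_3)(1+z_2z_4).$$

A zero would make $\varphi(z_3)/\varphi(z_2)$ negative, where $\varphi(z)=(1+z_1z)/(1+z_4z)$. But $\varphi$ maps the right half-plane onto a disc or a point, which is convex and omits $0$. So these symbols are stable too.

By the Lie–Trotter formula and Hurwitz's theorem, $R_V(w)$ has no zero for $\operatorname{Re}w>0$, because $R_V(0)=1$. The operator $\prod_iX_i$ commutes with $H'$ and with each $\hat n_i$, and it reverses each $Y_i$. Hence $R_V$ is even and all its zeros are imaginary. This gives the product in (9). The coefficient of $w^2$ is $Q_V$ by (6). ∎

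## Appendix B: Density of usable sites

We prove Lemma 2. In the magnon basis, $e^{-\beta H'}$, $Y_i$ and $\hat n_i$ have nonnegative entries. The coefficient of $w^{2\nu}$ in $R_V$ is therefore at least $\big\langle\binom{\hat N_V}{\nu}\big\rangle$, where $\hat N_V=\sum_{i\in V}\hat n_i$. By Lemma 1,

$$\mathbb P(\hat N_V\ge\nu)\le Q_V^\nu/\nu!\le(eQ_V/\nu)^\nu .\tag{B1}$$

Let $|I|=\ell$. We may assume that $\ell$ is large, by adjusting $C$. We estimate three obstructions, the first two at time $n\tau$.

*Sites on loops.* Suppose that at least $\ell/8$ sites of $I$ lie in $D$. By colour symmetry, at least $\ell/16$ of them have colour 1 with conditional probability at least $1/2$.

Independently choose a uniformly random subset $V\subset I$ of size $L=\lfloor10^{-3}\ell^{\sigma/6}\rfloor\ge128$. If at least $\ell/16$ sites have colour 1, the hypergeometric variable $\hat N_V$ has mean at least $L/16$ and variance at most its mean. By Chebyshev's inequality, $\hat N_V\ge\nu:=\lceil L/32\rceil$ with probability at least $1/2$.

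By Markov's inequality, with probability at least $3/4$ the set $V$ satisfies

$$Q_V\le2Lp+2L^2\bar G(\ell).$$

Both events thus occur with probability at least $1/4$. For such $V$, (11) gives $Q_V/\nu\le0.128<e^{-2}$. Applying (B1),

$$\mathbb P(|D\cap I|\ge\ell/8)\le8e^{-\nu}.$$

*Sites oriented downward.* For real $x$, (6) and the positivity of the matrix entries give

$$\langle e^{xM^z_I}\rangle\le(\cosh x)^\ell R_I(|\tanh x|)\le e^{x^2(\ell/2+Q_I)}\le e^{2x^2\ell^{2-\sigma/6}}.$$

Hence $\mathbb P(M^z_I\le-\ell/8)\le e^{-\ell^{\sigma/6}/512}$. Outside this event, at least $7\ell/16$ sites point upward.

*Sites meeting links or pins.* Let $\mathcal N$ count the links and pins touching $I\times W_n$. Their total Poisson intensity is at most $3\tau\ell(\bar J+1)=\ell/100$. Adding one link or pin increases the number of loops by at most one. The multivariate Mecke formula [17] therefore gives

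$$\mathbb E\binom{\mathcal N}{\nu}\le\frac{(\ell/50)^\nu}{\nu!},\qquad\text{so}\qquad \mathbb E\,2^{\mathcal N}\le e^{\ell/50}.$$

Thus $\mathbb P(\mathcal N\ge\ell/16)\le e^{-c\ell}$. Outside this event, fewer than $\ell/8$ sites are touched.

If none of the three obstructions occurs, then, allowing for the site of $o$,

$$|U_n\cap I|\ge\frac{7\ell}{16}-\frac\ell8-\frac\ell8-1\ge\frac\ell8 .$$

All three probabilities decay faster than any power of $\ell$. ∎

## Appendix C: Equation for the hitting probability

We prove Lemma 3. In the $Z$ basis, a configuration with compatible spins has the Poisson weight multiplied by $2^{-\#\text{pins}}$. Fix the spins, the pins and the links that are not silent. The silent links then form a Poisson process. They are crosses at rate $u_{ij}$ between parallel spins and bars at rate $v_{ij}$ between antiparallel spins. In both cases, a silent link exchanges the continuations of two oriented trajectories.

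Now also fix $\mathcal L$ and the links it uses, and let $\eta$ be the set of remaining silent links. A set $\eta$ is consistent with these data exactly when

1. its links join free points, and
2. it produces no further loop avoiding $o$.

By the multivariate Mecke formula, the conditional law of $\eta$ is the Poisson law with rates $c_{ij}(t)$, conditioned on the second property. Call such an $\eta$ *admissible*. In the rest of this appendix, components are cut at $o$ as well as at the pins. Admissibility then means that all free components are paths.

Let $\chi$ be the indicator that the path through a point ends at $o$. Along a strand, $\chi$ changes only at the links of $\eta$. We compute its mean change over a piece of strand by the Mecke formula. To do so, insert a link between $(i,t)$ and $(j,t)$ into an unconditioned Poisson configuration $\eta$, and require the result to be admissible. There are three cases.

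- **$\eta$ is admissible and the points lie on different paths.** The insertion is admissible. On line $i$, the value of $\chi$ is $\chi_j$ before the link and $\chi_i$ after it. The increment is $\chi_i-\chi_j$.
- **$\eta$ is admissible and the points lie on the same path.** The insertion creates a loop and is excluded. Here $\chi_i-\chi_j=0$, so the same expression applies.
- **$\eta$ is not admissible.** The insertion can be admissible only if it merges a loop into a path. Both passages through the link then lie on that path, and the increment is zero.

Divide by the probability of admissibility. The change of $f$ over the piece is then $\int\sum_jc_{ij}(f_i-f_j)\,ds$, which is (13). ∎

## Appendix D: Averages over space-time boxes

We prove Lemma 4. Define

$$\mathcal E(I,n)=\sum_{i\in I}\int_{W_n}e_i\,dt .$$

The windows used below cover almost every time at most twice. By (14), $\sum_n\mathcal E(I,n)\le8\lambda$. If $I$ is good at $n$, let $A(I,n)$ be the average of $g$ over $(U_n\cap I)\times W_n$. Otherwise put $A(I,n)=0$.

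### 1. A single window

Let $I$ be good at $n$ and have length $\ell$. Let $A_t$ be the average of $g_j(t)$ over $j\in U_n\cap I$. The second bound in (15) gives

$$|A_t-A(I,n)|^2\le32\,\mathcal E(I,n)/\ell .$$

Distinct points of $F_\uparrow$ in $I$ at the same time have $c_{ij}\ge\ell^{-\alpha}/2$. The first bound in (15) therefore gives

$$\sum_{i\in I:\,(i,t)\in F_\uparrow}(g_i(t)-A_t)^2\le16\,\ell^{\alpha-1}\sum_{i\in I}e_i(t).$$

Combining the two,

$$\int_{(I\times W_n)\cap F_\uparrow}[g-A(I,n)]^2\le C\ell^{\alpha-1}\mathcal E(I,n).\tag{D1}$$

If $I'\subset I$ is also good at $n$ and $|I'|\ge\ell/3$, restricting (D1) to $(U_n\cap I')\times W_n$ yields

$$|A(I',n)-A(I,n)|^2\le C\ell^{\alpha-2}\mathcal E(I,n).\tag{D2}$$

If $I$ is also good at $n+1$, apply (D1) for both windows on $(U_n\cap I)\times(W_n\cap W_{n+1})$. This yields

$$|A(I,n+1)-A(I,n)|^2\le C\ell^{\alpha-2}[\mathcal E(I,n)+\mathcal E(I,n+1)].\tag{D3}$$

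### 2. Transport in time

Summing (D3) over the windows of a box loses too much. We first replace $A$ by an average that changes more slowly.

Split $I$ repeatedly into two halves whose lengths differ by at most one. The resulting tree has fewer than $2\ell$ arcs. For an arc $K$ of the tree that is good at $n$, define $\Phi(K,n)$ recursively:

- if $|K|=1$ or one of its halves is bad at $n$, put $\Phi(K,n)=A(K,n)$;
- otherwise, let $\Phi(K,n)$ be the mean of $\Phi$ over the two halves, weighted by their relative lengths $w_1,w_2\in[\frac13,\frac23]$.

Induction on $|K|$ gives

$$|\Phi(K,n)-A(K,n)|\le C|K|^{(\alpha-2)/2}\sqrt{\mathcal E(K,n)}.\tag{D4}$$

Indeed, $\mathcal E$ is additive over the halves. By the Cauchy–Schwarz inequality, their errors contribute the right side of (D4) multiplied by at most

$$(w_1^\alpha+w_2^\alpha)^{1/2}\le(2/3)^{(\alpha-1)/2}<1 .$$

The remaining error is bounded by (D2), so the induction closes with a large enough constant.

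Let $\Omega_I$ be the event that $I$ is good at every $n$ with $-m\le n<m$. Lemma 2 gives $\mathbb P(\Omega_I^c)\le C\ell^{-2}$.

On $\Omega_I$, consider two consecutive indices $n$ and $n+1$. Starting from $I$, split an arc whenever both halves are good at both indices. This produces a partition $\mathcal P_n$ of $I$. At both indices, $\Phi(I,\cdot)$ is the length-weighted mean of $\Phi(K,\cdot)$ over $K\in\mathcal P_n$. By (D3) and (D4),

$$|\Phi(I,n+1)-\Phi(I,n)|\le\frac C\ell\sum_{K\in\mathcal P_n}|K|^{\alpha/2}\,[\mathcal E(K,n)+\mathcal E(K,n+1)]^{1/2}.$$

Sum over $n$. The Cauchy–Schwarz inequality and (14) give

$$\Big(\operatorname*{osc}_n\Phi(I,n)\Big)^2\le\frac{C\lambda}{\ell^2}\sum_n\sum_{K\in\mathcal P_n}|K|^\alpha .$$

Every $K\in\mathcal P_n$ with $|K|>1$ has a half that is bad at $n$ or $n+1$. By Lemma 2, each arc of the tree thus contributes at most $C|K|^{\alpha-3}\le C$ in expectation to the inner sum. Hence

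$$\mathbb E\Big[\mathbf 1_{\Omega_I}\big(\operatorname*{osc}_n\Phi\big)^2\Big]\le C\lambda m/\ell\le C\lambda\ell^{-\sigma}.$$

By (D4), the average of $(\Phi-A)^2$ over the $2m$ windows is at most $C\lambda\ell^{\alpha-2}/m\le C\lambda\ell^{-\sigma}$. Outside $\Omega_I$ we use $0\le A\le\lambda$. Let $a(I)$ be the average of $A(I,n)$ over $-m\le n<m$. We have shown that

$$\mathbb E\,\frac1{2m}\sum_{n=-m}^{m-1}[A(I,n)-a(I)]^2\le C\lambda\ell^{-\sigma}.\tag{D5}$$

### 3. Summation over scales

Choose nested arcs $I=I_0\subset I_1\subset\cdots$ with lengths $\ell_{j+1}=\min(2\ell_j,N)$, ending with the whole ring. The difference $a(I_j)-a(I_{j+1})$ is the average, over the windows of $I_j$, of

$$[A(I_j,n)-A(I_{j+1},n)]+[A(I_{j+1},n)-a(I_{j+1})].$$

We bound the first bracket by (D2) and (14) on $\Omega_{I_j}\cap\Omega_{I_{j+1}}$, and by $\lambda$ elsewhere. We bound the second by (D5), since consecutive boxes have comparable numbers of windows. In the norm of $L^2(\mathbb P)$,

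$$\|a(I_j)-a(I_{j+1})\|_2\le C\sqrt\lambda\;\ell_j^{-\sigma/2}.$$

These bounds form a geometric series because $\alpha<3$.

For the whole ring, use $g\le\lambda$, $g\le f$, and $\mathbb Ef_j(t)\le\mathbb P(o\leftrightarrow(j,t))$. By (7) and the lower bound on $h$,

$$\mathbb E\,a(\text{ring})^2\le\lambda\,\mathbb E\,a(\text{ring})\le\frac{C\lambda}{hN^{(\alpha+1)/2}}\le C\lambda N^{-\sigma/2}.$$

Consequently,

$$\mathbb E\,a(I)^2\le C\lambda(\ell^{-\sigma}+N^{-\sigma/2}).$$

By (D5), the same bound holds for the window average of $\mathbb E\,A(I,n)^2$.

Finally, the windows cover $\Lambda_I$. On $\Omega_I$, summing (D1) and using (14) gives

$$\frac1{|\Lambda_I|}\int_{\Lambda_I\cap F_\uparrow}g^2\le\frac Cm\sum_nA(I,n)^2+C\lambda\,\frac{\ell^{\alpha-2}}m .$$

The complement of $\Omega_I$ contributes at most $C\lambda^2\ell^{-2}$ to the expectation. This proves (16). ∎
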